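\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}
\newcommand{\an}{\mathrm{an}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\env}{\mathrm{P}}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\CO}{\mathcal O}
\newcommand{\CZ}{\mathcal Z^{1,1}}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{Effective approximation of non-archimedean psh envelopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an effective form of the envelope conjecture. On a geometrically unibranch polarized variety over any complete non-archimedean field, sections of degree $m$ approximate the psh envelope of a PL function uniformly, with error $O(m^{-\alpha})$. On smooth varieties $\alpha=1$, which is optimal. Over algebraically closed fields the estimate is uniform in a larger class of obstacles, and we show that for this class no exponent works for all normal varieties. From the uniform estimate we deduce that a projective variety over any complete non-archimedean field has the envelope property in every real class if and only if it is unibranch.
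\end{abstract}
\maketitle

\section{Introduction}

Variational methods in pluripotential theory rest on the fact that a regularized supremum of psh functions is psh. On a projective Berkovich space, psh functions are defined by means of global sections, so this fact becomes an existence statement for sections. In this paper we prove it with a bound on their degree.

Let $K$ be a complete non-archimedean field, possibly trivially valued, and let $X$ be a projective variety over $K$. Let $\CZ(X)$ be the space of $\Q$-line bundles with a model metric. Take $\theta\in\CZ(X)$, with underlying bundle $L$, and $f\in C^0(X^\an)$. For $s\in H^0(X,mL)$ put $\|s\|_f=\sup|s|e^{-mf}$, and set
\[
\env_{\theta,m}(f)=\frac1m\log\sup_{s\ne0}\frac{|s|}{\|s\|_f},\qquad \env_\theta(f)=\sup_m\env_{\theta,m}(f).
\]
One says that $\theta$ has the \emph{envelope property} if $(\sup_iu_i)^\star$ is $\theta$-psh for every nonempty family of $\theta$-psh functions which is uniformly bounded above. When $L$ is ample, $\env_\theta(f)$ is the psh envelope of $f$, and the envelope property means that $\env_{\theta,m}(f)\to\env_\theta(f)$ uniformly for all $f$ \cite[\S7]{BE21}. The envelope conjecture \cite[Conjecture 5.14]{BJ22} predicts this property on unibranch varieties.

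For smooth $X$ and ample $L$, it was proved with multiplier ideals over discretely or trivially valued fields of residue characteristic zero \cite{BFJ16,BJ22}. Test ideals give it over certain other discretely valued fields, assuming resolution of singularities \cite{GJKM19,FGK25}. Two recent results treat singular varieties. Wu \cite[Theorem 7.1]{Wu26} proved the conjecture for semipositive forms on geometrically unibranch varieties, over discretely or trivially valued fields of residue characteristic zero. Building on his work, Fang, Han and Xia \cite{FHX26} proved it for all real classes over algebraically closed trivially valued fields of any characteristic. Both statements are qualitative.

To state an effective result, fix an embedding $X\subset\PP^{N-1}$. For points $x,y$ with values in a valued extension of $K$, let $d(x,y)=|x\wedge y|/(|x||y|)$. We say that $f\in C^0(X^\an)$ has \emph{level} $t\ge1$ if $|f|\le t$, and $f(x)=f(y)$ whenever $d(x,y)\le e^{-t}$. Every PL function has finite level.

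\begin{thmA}
Let $X$ be a geometrically unibranch projective variety over any complete non-archimedean field $K$, and let $\theta$ be a model metric on an ample line bundle $L$. There is $\alpha\in(0,1]$, depending only on $(X,L)$ and equal to $1$ if $X$ is smooth, with the following properties.
\begin{enumerate}
\item For every PL function $f$, we have $\sup\big(\env_\theta(f)-\env_{\theta,m}(f)\big)=O(m^{-\alpha})$.
\item If $K$ is algebraically closed, there are $C$ and $m_0$ such that
\[
0\le \env_\theta(f)-\env_{\theta,m}(f)\le C\,t\,m^{-\alpha}
\]
for all $m\ge m_0$, all $t\ge1$ and all $f$ of level $t$.
\end{enumerate}
\end{thmA}

For smooth varieties and PL obstacles, the order $1/m$ is implicit in the multiplier and test ideal arguments quoted above, in the cases where they apply.

The linear dependence on $t$ in (2) lets us approximate functions with logarithmic poles by sections of a fixed degree. This gives the full conjecture, with no positivity assumption on the class and no restriction on the field.

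\begin{thmB}
Let $X$ be a projective variety over any complete non-archimedean field. Every $\theta\in\CZ(X)\otimes\R$ has the envelope property if and only if $X$ is unibranch.
\end{thmB}

The necessity of the condition is due to Boucksom and Jonsson in the trivially valued case \cite[Theorem 5.12]{BJ22}.

It is natural to ask whether Theorem A holds with $\alpha=1$ on singular varieties. It does not, and no other fixed exponent works either.

\begin{thmC}
Let $K$ be algebraically closed with $|K^\times|=\R_{>0}$.
\begin{enumerate}
\item On $\PP^1$ there is a PL function for which the error in Theorem A is at least $1/m$ for all odd $m$.
\item Suppose that $\operatorname{char}K>0$. For every $\alpha>0$ there are a normal projective variety $X$, a model metric $\theta$ on an ample line bundle, and a function $f$ of finite level, such that $\sup(\env_\theta(f)-\env_{\theta,m}(f))$ is not $O(m^{-\alpha})$.
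\end{enumerate}
\end{thmC}

The function in (2) is not PL. We do not know the best exponent for PL functions on singular varieties, nor whether (2) holds in characteristic zero.

\medskip

We now describe the proof of Theorem A. It uses neither resolutions nor alterations, and does not assume any earlier case of the conjecture. The first step replaces a fractional power of a section by an actual section, with a loss controlled by a Jacobian. The tools are the flatness of absolute integral closures and the Brian\c con--Skoda theorem. The argument is modelled on uniform bounds for symbolic powers and valuation ideals \cite{HH02,ELS03,MS18}, and it settles the smooth case.

For singular $X$ we apply the first step on the ambient projective space. We must then compare the polynomial hull of a subset of the cone over $X$ with the hull of a thin tube around that subset. We do this by a quantitative version of the argument of Forn\ae ss and Narasimhan \cite{FN80}. The idea of transporting their argument to Berkovich spaces, through a local maximum principle and norms under finite projections, is Wu's \cite{Wu26}. What we add is a Harnack inequality, in the spirit of Izumi's theorem \cite{Izu85}, which is uniform in the point and in the scale. With it, an induction on the size of a cluster of sheets replaces stratifications and strictly psh functions.

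\medskip

Section \ref{sec:prelim} contains preliminaries. Sections \ref{sec:roots} and \ref{sec:hulls} carry out the two steps just described. Theorems A, B and C are proved in Sections \ref{sec:conv}, \ref{sec:conj} and \ref{sec:sharp}.

\subsection*{Notations and Conventions}
\begin{itemize}
\item Varieties are reduced. A variety is unibranch if its normalization map is bijective, and geometrically unibranch if that map is universally bijective.
\item Vectors carry the maximum norm, and $\D$ is the closed unit polydisc in $\A^{N,\an}$.
\item $\Omega$ denotes a complete algebraically closed extension of $K$, enlarged when necessary. Berkovich points are represented by $\Omega$-points.
\item The constant $C$ may change from line to line.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Fubini--Study functions and psh functions}
For $\theta\in\CZ(X)$ with bundle $L$, let $\FS(\theta)$ be the set of functions $\frac1m\max_j(\log|s_j|+c_j)$ which are not identically $-\infty$ on any irreducible component. Here the $s_j\in H^0(X,mL)$ are finite in number and $c_j\in\R$. A \emph{positive form} is a form $\omega$ on an ample $\Q$-line bundle for which $0$ is such a function, with rational $c_j$.

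Every $\theta\in\CZ(X)$ is a difference of positive forms, and PL functions are dense in $C^0(X^\an)$; see \cite[\S5]{BE21}. In particular:
\begin{equation}\label{eq:cover}
\parbox{0.85\textwidth}{for some $k\ge1$, the space $X^\an$ is a finite union of affinoid domains on each of which $kL$ has a generator of constant norm.}
\end{equation}
We have $\FS(\theta)+\FS(\theta')\subset\FS(\theta+\theta')$. If $\FS(\theta)\neq\emptyset$, then $\env_\theta(f)$ is the supremum of the $w\in\FS(\theta)$ with $w\le f$. The sequence $m\env_{\theta,m}(f)$ is superadditive. Almost orthogonal bases show that $\env_{\theta,m}(f)$ is uniformly approximated from below by finite maxima as above. So it is continuous when $mL$ is globally generated. A PL obstacle $f$ can always be absorbed into the metric.

Let $\theta=\sum a_\nu\omega_\nu$, with $a_\nu\in\R$ and $\omega_\nu$ positive. Following \cite{BJ22}, a function is \emph{$\theta$-psh} if it is not identically $-\infty$ on any component and is the limit of a decreasing net $w_i\in\FS(\sum a_{\nu,i}\omega_\nu)$, with rational $a_{\nu,i}\to a_\nu$. For the comparison between nets and the sequences used in \cite{Wu26}, see \cite[\S2.2]{Wu26}.

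\subsection{Functions of finite level}\label{ss:level}
A PL function is a rational linear combination of functions $\log\max_j(e^{c_j}|G_j(z)|/|z|^k)$, where the $G_j$ are forms of degree $k$ without common zero on $X$. Forms are Lipschitz on $\D$, so PL functions have finite level. Let $s$ be a section of a line bundle with a model metric. Up to a PL function, $\log|s|$ has the same shape, with common zeros allowed. Hence $\max\{\log|s|,-M\}$ has level $M+O(1)$ for $M\ge1$. A change of embedding changes levels by a bounded amount.

\subsection{Ground field extension}
Let $K'/K$ be a complete algebraically closed extension and $X'=(X_{K'})_{\rm red}$. We pull functions back to $X'$ and denote envelopes on $X'$ by $\env'$. Clearly $\env_\theta(f)\le\env'_\theta(f)$.

\begin{lemma}\label{lem:descent}
\begin{enumerate}
\item If $K$ is algebraically closed, then $\env'_{\theta,m}(f)\le\env_{\theta,m}(f)+1/m$ for all continuous $f$.
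\item In general there are $k,q\ge1$ and $C$ such that $\env'_{\theta,m}(0)\le\env_{\theta,qm}(0)+C/m$ whenever $k\mid m$.
\end{enumerate}
\end{lemma}
\begin{proof}
A section on $X_{K'}$ can be written as $\sum c_j\sigma_j$, with $\sigma_j$ defined over $K$ and with $c_j\in K'$ such that $|\sum b_jc_j|\ge\frac12\max|b_jc_j|$ for all $b_j\in K$. Its absolute value is at most $\max|c_j||\sigma_j|$. So we need to bound the norms of the $c_j\sigma_j$.

In (1), the tensor norm on $\mathcal H(x)\otimes_KK'$ is multiplicative for every $x\in X^\an$ \cite[Corollaire 3.14]{Poi13}. It therefore defines a point above $x$, and $\max|c_j|\|\sigma_j\|_f\le2\|\sum c_j\sigma_j\|_f$.

In (2), take $k$ as in \eqref{eq:cover}. Take $q=1$ in characteristic zero. Otherwise let $q$ be a power of the characteristic such that all nilpotent local functions on $X_{K'}$ have vanishing $q$-th power. For $\sigma\in H^0(X',mL)$, the $q$-th powers of local lifts glue to a section $\sum c_j\sigma_j$ on $X_{K'}$. Let $\mathcal A$ be the algebra of one of the affinoids in \eqref{eq:cover}. On $(\mathcal A\hat\otimes K')_{\rm red}$ the quotient norm is equivalent to the supremum norm \cite[Proposition 2.1.4]{Ber90}. Thus the lifts can be chosen with tensor norm at most $C$ times their supremum norm. This gives $|c_j|\|\sigma_j\|_0\le C\|\sigma\|_0^q$, with $C$ independent of $m$.
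\end{proof}

\subsection{Cones and adapted coordinates}\label{ss:cones}
In Sections \ref{sec:roots} and \ref{sec:hulls}, $K$ is algebraically closed with $|K^\times|=\R_{>0}$, and $X\subset\PP^{N-1}$ is irreducible. We write $\env_m$ and $\env$ for the envelopes attached to the standard metric on $\CO(1)$. Let $Y\subset\A^N$ be the cone over $X$, and $n=\dim Y$. If $X$ is unibranch, so is $Y$. Indeed, the normalization of $Y$ is graded and has a single point above the vertex.

Put $\pi(z)=(z_1,\dots,z_n)$. We call the coordinates \emph{adapted} if $|\pi(y)|=|y|$ on $Y$ and $z_{n+1}$ is a separable primitive element of $K(Y)/K(z_1,\dots,z_n)$. Then $\pi|_Y$ is finite, say of degree $d$. If $Q$ is the minimal polynomial of $z_{n+1}$, then $\Delta=Q'(z_{n+1})$ is a form of degree $d-1$. For $Y=\A^N$ we put $d=1$ and $\Delta=1$.

General linear coordinates become adapted once $z_{n+1},\dots,z_N$ are multiplied by a small constant. Given a smooth point of $X$, a general choice makes $\Delta$ nonzero there.

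\section{Roots of sections}\label{sec:roots}

Let $V$ be a complete discrete valuation ring with finite residue field and uniformizer $\varpi$. Write $S^+$ for the absolute integral closure of a domain $S$. We use two known theorems.
\begin{itemize}
\item[(F)] For $R=V[z_1,\dots,z_n]$ and $e\ge1$, the module $R^+/\varpi^eR^+$ is flat over $R/\varpi^eR$. This follows from the Cohen--Macaulay property of $R^+$, proved in \cite{HH92} in equal characteristic and in \cite[Theorem 1.1]{Bha20} in mixed characteristic.
\item[(BS)] Let $S\supset V$ be a domain of finite type over $V$, and let $\mathfrak a\subset S$ be an ideal with $N$ generators, one of which is a power of $\varpi$. For $m\ge N$, an element of $S^+$ which is integral over $\mathfrak a^m$ lies in $\mathfrak a^{m-N+1}S^+$. See \cite[Theorem 7.1]{HH95} in equal characteristic, and \cite[Theorem 2.13]{Hei97} or \cite{RS24} in mixed characteristic.
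\end{itemize}

\begin{prop}\label{prop:roots}
Use adapted coordinates. Let $x,y_1,\dots,y_l\in Y(K)$ have norm one, and let $a_1,\dots,a_l,\rho\in K^\times$ with $|\rho|<1$. Let $F$ be a form of degree $k\ge1$ such that
\[
|F(z)|^{1/k}\le|a_i|\max\{|\rho|,|z\wedge y_i|\}\qquad(z\in Y(K),\ |z|\le1,\ 1\le i\le l).
\]
Then for every $m\ge N$ there is a form $g$ of degree $m+2d-2$ with
\[
|g(x)|\ge|\Delta(x)|^2|F(x)|^{m/k},\qquad |g(y_i)|\le|a_i|^m|\rho|^{m-N}.
\]
\end{prop}
\begin{proof}
\textbf{Step 1.} Fix $N,n,d,k,l,m$, and the number and degrees of the equations of $Y$. The proposition is then a first-order sentence about nontrivially valued algebraically closed fields. Their theory is complete once the characteristic and the residue characteristic are fixed \cite{Rob56}. By compactness, residue characteristic zero follows from the other cases. So we may replace $K$ by an algebraic closure of $\Q_p$ or of $\mathbb F_p((\varpi))$.

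After scaling $F$ and the $a_i$, all the data, and the $k$-th roots of $F(x)^m$, are defined over a ring $V$ as above. Let $S$ be the image of $V[z_1,\dots,z_N]$ in $K[Y]$. It is a graded domain, finite over $R=V[z_1,\dots,z_n]$ because $|\pi(y)|=|y|$. Thus $S^+=R^+$.

\smallskip
\textbf{Step 2.} Choose $G\in S^+$ with $G^k=F^m$. Let $\mathfrak a_i\subset S$ be generated by $\rho$ and by a basis of the integral linear forms vanishing at $y_i$. These are $N$ generators. The Rees valuations of $a_i\mathfrak a_i$ are positive on $\varpi$, so they define points of the affinoid $Y^\an\cap\D$. Rigid points are dense in this affinoid, so the hypothesis holds at these valuations. Hence $G/a_i^m$ is integral over $\mathfrak a_i^m$. By (BS),
\[
G\in J_iS^+,\qquad J_i=a_i^m\mathfrak a_i^{m-N}.
\]
The ideal $J=\bigcap J_i$ is homogeneous and contains a power of $\varpi$. We claim that $\Delta^2G\in JS^+$.

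Write $w=z_{n+1}$ and $Q(W)=(W-w)\sum b_jW^j$. The element $\sum w^j\otimes b_j$ of $S\otimes_RS$ is killed by $a\otimes1-1\otimes a$ for all $a\in R[w]$. Since $\Delta S\subset R[w]$, the element $\eta=\sum\Delta w^j\otimes b_j$ is killed by $a\otimes1-1\otimes a$ for all $a\in S$. Therefore $b\mapsto(1\otimes b)\eta$ is an $S$-linear map from $S^+$ to $B=S\otimes_RR^+$, where $S$ acts on the first factor. It sends $G$ into $\bigcap J_iB$, which equals $JB$ by (F). The multiplication map $B\to S^+$ sends $\eta$ to $\Delta^2$, and the claim follows.

\smallskip
\textbf{Step 3.} The map $S\to V[\lambda]$ given by $z\mapsto\lambda x$ extends to $S^+\to V[\lambda]^+$. It sends $\Delta^2G$ to $c\lambda^{m+2d-2}$, where $c\in V$ and $|c|=|\Delta(x)|^2|F(x)|^{m/k}$. Normal surfaces are Cohen--Macaulay, so $V[\lambda]^+$ is faithfully flat over $V[\lambda]$. Hence $c\lambda^{m+2d-2}$ lies in the ideal of $V[\lambda]$ generated by the $g(x)\lambda^{\deg g}$, for homogeneous $g\in J$. Some such $g$ therefore has degree at most $m+2d-2$ and $|g(x)|\ge|c|$. We raise its degree by multiplying by a coordinate which is a unit at $x$. The bound at $y_i$ holds because $g\in J_i$.
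\end{proof}

\begin{cor}\label{cor:roots}
Let $Y'$ be either $Y$, in adapted coordinates, or $\A^N$, and let $d,\Delta$ refer to $Y'$. Let $f$ have level $t\le T$. Let $F$ be a form of degree $k\ge1$ with
\begin{equation}\label{eq:tube}
|F(z)|^{1/k}\le e^{f(y)}\max\{1,e^T|z\wedge y|\}
\end{equation}
for all $z\in Y'(K)$ and $y\in Y(K)$ such that $|z|\le1=|y|$. Then, for $m\ge N+2d$ and $x\in Y(K)$ of norm one,
\[
\env_m(f)(x)\ge\frac1k\log|F(x)|-\frac{(N+4d+1)T-2\log|\Delta(x)|}m .
\]
\end{cor}
\begin{proof}
Consider the space of restrictions to $X$ of forms of degree $m$. Among the functionals $g\mapsto cg(y)$, with $y\in Y(K)$, $|y|=1$ and $|c|=e^{-mf(y)}$, choose a basis of the dual space whose determinant is maximal up to a factor $2$. Let $y_i$ be the corresponding points. Cramer's rule and the density of $X(K)$ give $\|g\|_f\le2\max|g(y_i)|e^{-mf(y_i)}$.

Apply Proposition \ref{prop:roots} on $Y'$ with $m-2d+2$ in place of $m$, with $|\rho|=e^{-T}$ and with $|a_i|=e^{f(y_i)+T}$. We get $g$ with $\|g\|_f\le2e^{(N+2d)T}$. Since $|F(x)|^{1/k}\le e^t$, we also have $|g(x)|\ge e^{-2dT}|\Delta(x)|^2|F(x)|^{m/k}$.
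\end{proof}

\section{Polynomial hulls of tubes}\label{sec:hulls}

For a nonempty set $E\subset\D$, let $\widehat E$ be the set of $z$ such that $|G(z)|\le\sup_E|G|$ for all polynomials $G$. Let $E_t$ be the set of points represented by $z+v$, where $z,v\in\Omega^N$, $z$ represents a point of $E$, and $|v|\le e^{-t}$. In this section $Y$ is unibranch and the coordinates are adapted.

\begin{thm}\label{thm:hull}
There are $\beta,C>0$, depending only on $Y\subset\A^N$, with the following property. Let $E\subset Y^\an\cap\D$, $T\ge t\ge1$ and $M\ge0$. Let $F$ be a polynomial with $\log|F|\le0$ on $E_t\cap Y^\an$ and $\log|F|\le M$ on $\D\cap Y^\an$. Then
\[
\log|F|\le CM(t/T)^\beta\qquad\text{on }\widehat{E_T}\cap Y^\an .
\]
\end{thm}

\subsection{The local maximum principle}
The next lemma is a variant for analytic functions of the principle in \cite[\S5.2]{Wu26}. The proof is the usual one by a Cousin problem; compare \cite{Ros06}.

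\begin{lemma}\label{lem:rossi}
Let $\D=W_1\cup W_2$, where $W_1,W_2$ are finite unions of rational domains. Let $g\in\CO(W_1)$. If $|g|\le1$ on $E\cap W_1$ and on $\widehat E\cap W_1\cap W_2$, then $|g|\le1$ on $\widehat E\cap W_1$.
\end{lemma}
\begin{proof}
By scaling, we may assume that the given inequalities are strict. The set $\widehat E$ is the intersection of the Weierstrass domains $P\subset\D$ containing $E$. By compactness, $|g|<1$ on $P\cap W_1\cap W_2$ for one of them. By Tate's acyclicity theorem and the open mapping theorem, we can write $g^l=a_l-b_l$ on this set, with $a_l\in\CO(P\cap W_1)$ and $b_l\in\CO(P\cap W_2)$ bounded independently of $l$. The functions $g^l-a_l$ and $-b_l$ glue to functions on $P$ which are uniformly bounded on $E$. Polynomials are dense in $\CO(P)$, so these functions are uniformly bounded on $\widehat E$. Thus the powers $g^l$ are uniformly bounded on $\widehat E\cap W_1$.
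\end{proof}

\subsection{Norms under the projection}
For $b\in\Omega^n$, let $y_1(b),\dots,y_d(b)$ be the points of $Y$ above $b$, repeated so that the field norm of any $h\in K[Y]$ takes the value $\prod h(y_i(b))$ at $b$. Such a list is obtained by lifting $b$ to the Galois closure of $Y\to\A^n$. Put
\[
\Pi(b;\lambda)=\prod_{i=1}^d\big(\lambda_0+\lambda\cdot y_i(b)\big)\in K^\circ[b,\lambda_0,\dots,\lambda_N].
\]

\begin{lemma}\label{lem:norm}
\begin{enumerate}
\item Let $W$ be a reduced analytic space over $\A^{n,\an}$. Let $Z$ be open and closed in $W\times_{\A^n}Y^\an$, and let $h\in\CO(Z)$. The number of indices $i$ with $y_i\in Z$ is locally constant on $W$. The elementary symmetric functions of the corresponding values of $h$ are analytic on $W$.
\item Let $D$ be a polydisc of radius at most $r^d$ inside the unit polydisc of $\A_\Omega^{n,\an}$. Every closed ball of radius $r$ in $\A_\Omega^{N,\an}$ meets $Y_\Omega^\an\cap\pi^{-1}(D)$ in an open and closed subset.
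\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $e_j$ generate $K[Y]$ over $K[\A^n]$. Extend $h$ by zero. Over an affinoid of $W$ we have $h=\sum u_je_j$ with $u_j$ analytic. The coefficients of the characteristic polynomial of $\sum u_je_j$ are polynomials in the $u_j$ over $K[\A^n]$, so they are analytic. For the first assertion, consider the norm of the function equal to $c$ on $Z$ and to $1$ elsewhere, where $0<|c|<1$.

(2) Let $b$ be the centre of $D$, and let $y$ lie above $b'\in D$. Substitute $\lambda_0=-\lambda\cdot y$ in $\Pi(b;\lambda)-\Pi(b';\lambda)$ and take Gauss norms. We get $\prod|y_i(b)-y|\le r^d$. So $Y_\Omega^\an\cap\pi^{-1}(D)$ is covered by finitely many closed balls of radius $r$, and such balls are equal or disjoint.
\end{proof}

The next lemma is the only place in this section where $Y$ needs to be unibranch. A \emph{factorization of order $h$ at $b$} is an identity $\Pi(b+u;\lambda)=\Pi_1\Pi_2$ over $\Omega[u_1,\dots,u_n]/(u)^{h+1}$, with $\Pi_1,\Pi_2$ homogeneous in $(\lambda_0,\dots,\lambda_N)$ and monic in $\lambda_0$. A \emph{root} of $\Pi_j$ is a point $y$ such that $\lambda_0+\lambda\cdot y$ divides $\Pi_j|_{u=0}$.

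\begin{lemma}\label{lem:separation}
There are $h\ge1$ and $C_0\ge1$ with the following property. Suppose that $|b|\le1$, and that the coefficients of a factorization of order $h$ at $b$ are bounded by $e^s$, where $s\ge1$. Then $|y-y'|\ge e^{-C_0s}$ for every root $y$ of $\Pi_1$ and every root $y'$ of $\Pi_2$.
\end{lemma}
\begin{proof}
We claim that, for some $h$, the two factors of a factorization of order $h$ over $K$ never have a common root. Otherwise an ultraproduct gives a factorization over $K^*[[u]]$ with a common root, where $K^*$ is an ultrapower of $K$.

The variety $Y_{K^*}$ is unibranch. By excellence, its completed local rings are domains. Thus $\Pi(b+u;\lambda)=\prod_y\Pi_y$, where $y$ runs over the distinct points above $b$, and $\Pi_y$ is the norm of $\lambda_0+\lambda\cdot z$ from the field $\operatorname{Frac}\widehat\CO_{Y,y}$. This field is separable over $\operatorname{Frac}K^*[[u]]$ and is generated by the $z_j$, so $\Pi_y$ is irreducible. Its only root is $y$. Each $\Pi_y$ occurs in just one of the two factors, which proves the claim.

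For this $h$, the tuples $(b,\Pi_1,\Pi_2,y,y')$ form an affine $K$-scheme of finite type on which $y-y'$ has no zero. The Nullstellensatz gives an identity $1=\sum c_j(y_j-y'_j)$ on it, with fixed polynomials $c_j$. At the tuples in the statement, $|c_j|\le e^{C_0s}$.
\end{proof}

\subsection{A Harnack inequality}
Put $a=2C_0dh+1$. Let $B(x,t)\subset Y_\Omega^\an$ be the closed ball with centre $x$ and radius $e^{-t}$.

\begin{prop}\label{prop:harnack}
For every $\Lambda$ there is $H\ge1$ with the following property. Let $t\ge1$ and $dat\le T\le\Lambda t$. Let $x\in Y(\Omega)$ with $|x|\le1$, and let $F$ be a polynomial with $|F|\le1$ on $B(x,t)$. Let $b$ represent the Gauss point, over $\Omega$, of the polydisc $D'$ with centre $\pi(x)$ and radius $e^{-T}$. Then every point $y$ of $Y$ above $b$ with $|y-x|\le e^{-at}$ satisfies
\[
\log|F(y)|\ge H\log|F(x)|.
\]
\end{prop}
\begin{proof}
Let $D$ be the polydisc with centre $\pi(x)$ and radius $e^{-dt}$, and put $Z=B(x,t)\cap\pi^{-1}(D)$. By Lemma \ref{lem:norm}, the elementary symmetric functions $c_l$ of $F$ on the fibres of $Z$ are analytic on $D$. They are bounded by $1$. Order the points $y_1,\dots,y_k$ of $Z$ above $b$ so that the numbers $\nu_i=-\log|F(y_i)|$ increase. Put $\kappa=d+(h+1)\Lambda$ and $H_0=(d+1)\Lambda\kappa$. We shall prove:
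\begin{equation}\label{eq:gap}
\text{if }\nu_{j+1}>H_0\nu_j,\text{ then }|y_i-y_{i'}|>e^{-at}\text{ for all }i\le j<i'.
\end{equation}

\textbf{Step 1.} Assume that $\nu_{j+1}>H_0\nu_j$. Then $|c_j(b)|\ge e^{-d\nu_j}$, and $|c_l(b)|\le e^{-\nu_{j+1}}$ for $l>j$. Moreover $|c_l(b)|=\sup_{D'}|c_l|$ for all $l$. Restrict to a line $\zeta\mapsto b+\zeta w$, where $w\in K^n$ and $|w|=1$.

By the three circles inequality, $|c_l|\le e^{-\nu_{j+1}/\Lambda}$ on the disc $|\zeta|\le e^{-2dt}$ for $l>j$. By Jensen's formula, $c_j$ has at most $\nu_j/t$ zeros in this disc. None of them lies in $|\zeta|<e^{-T}$. Remove the open discs of radius $e^{-(h+1)T}$ around these zeros, and call the remaining affinoid $W$. Factoring out the zeros gives $|c_j|\ge e^{-\kappa\nu_j}$ on $W$.

Choose $\tau$ with $e^{-\nu_{j+1}/((d+1)\Lambda)}<\tau<e^{-\kappa\nu_j}$. On $W$ we have $|c_j|\tau^{-j}>|c_l|\tau^{-l}$ for all $l\ne j$. So in every fibre of $Z$ over $W$, exactly $j$ points have $|F|>\tau$, and the others have $|F|<\tau$. By Lemma \ref{lem:norm}, $\Pi=\Pi_1\Pi_2$ over $W$, where $\Pi_1$ is the product over these $j$ points. The coefficients of both factors are analytic on $W$ and bounded by $1$.

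\smallskip
\textbf{Step 2.} Let $g$ be one of these coefficients. By the Mittag-Leffler decomposition, $g$ is the sum of an analytic function on $|\zeta|\le e^{-2dt}$ and of one principal part for each removed disc, and all summands are bounded by $1$. Each principal part is bounded by $e^{-hT}$ on $|\zeta|<e^{-T}$. By Cauchy's inequalities, the Taylor coefficients of $g$ at $0$ of order at most $h$ are bounded by $e^{2dht}$.

The map $\pi|_Y$ is \'etale above $b$. So the factorization at $b$ extends uniquely to a formal one, which restricts on each line to the one just constructed. Letting $w$ vary, we obtain a factorization of order $h$ at $b$ with coefficients bounded by $e^{2dht}$. Lemma \ref{lem:separation} now gives \eqref{eq:gap}.

\smallskip
\textbf{Step 3.} Let $I=\{i:|y_i-x|\le e^{-at}\}$ and $\nu=\min_{i\in I}\nu_i$. By \eqref{eq:gap}, $\nu_i\le H_0^d\nu$ for all $i\in I$. Since $T\ge dat$, Lemma \ref{lem:norm} applies to $B(x,at)\cap\pi^{-1}(D')$. The $l$-th elementary symmetric function of $F$ on this set is bounded by $e^{-l\nu}$ at $b$, hence also at $\pi(x)$. Thus $|F(x)|\le e^{-\nu}$, and we take $H=H_0^d$.
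\end{proof}

\subsection{Proof of Theorem \ref{thm:hull}}
For $z\in\D$, let $y_1(z),\dots,y_d(z)$ be the points of $Y$ above $\pi(z)$, ordered by increasing distance from $z$. Put $\delta_i(z)=-\log|z-y_i(z)|\ge0$ and $\delta_{d+1}=0$.

We record two properties of the hull. First, $\widehat{E_T}$ is stable under translations by vectors of norm at most $e^{-T}$. Indeed, the Taylor coefficients $G_\gamma$ of a polynomial $G$ satisfy $|G_\gamma|e^{-T|\gamma|}\le\sup_{E_T}|G|$ on $E_T$, hence on $\widehat{E_T}$. Second, $\delta_1\ge T/d$ on $\widehat{E_T}$. Indeed, the coefficients of $\prod_i\lambda\cdot(y_i(z)-z)$ belong to $K^\circ[z]$ and vanish on $Y$, so they are bounded by $e^{-T}$ on $E_T$.

Put $U=\log|F|$ and $\mu(s)=\max\{0,\sup_{\widehat{E_s}\cap Y^\an}U\}$. The function $\mu$ is nonincreasing and bounded by $M$. For $0\le k\le d$ we prove the following.

\medskip
\textbf{Statement} $\mathbf S_k$: There are $\sigma_{k+1}\in(0,\frac1{2d}]$, $c_k\in(0,1]$ and $\Lambda_k\ge1$, depending only on $Y$, such that for $T\ge\Lambda_kt$,
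\[
z\in\widehat{E_T},\quad\delta_{k+1}(z)\le\sigma_{k+1}T\quad\Longrightarrow\quad U(y_1(z))\le(1-c_k)\,\mu(T/\Lambda_k).
\]

\medskip
Statement $\mathbf S_d$ gives $\mu(T)\le(1-c_d)\mu(T/\Lambda_d)$ for $T\ge\Lambda_dt$, and the theorem follows by iteration. Statement $\mathbf S_0$ is vacuous with $\sigma_1=1/(2d)$ and $c_0=\Lambda_0=1$.

Assume $\mathbf S_{k-1}$, and set
\[
\Lambda_k=\max\{\Lambda_{k-1},a/\sigma_k\},\quad \sigma_{k+1}=\frac{c_{k-1}\sigma_k}{4d},\quad S=\sigma_kT,\quad \mu=\mu(T/\Lambda_k).
\]
By translation invariance, $U\le\mu$ at all points of $Y$ within distance $e^{-S/a}$ of $\widehat{E_T}$.

\smallskip
\textbf{Step 1.} Consider the following subsets of $\D$:
\[
W_1=\{\delta_k\ge S,\ \delta_{k+1}\le S/2\},\qquad W_2=\{\delta_k\le S\}\cup\{\delta_{k+1}\ge S/2\}.
\]
They cover $\D$, and they are finite unions of rational domains. To see the latter, write $\prod_i(\lambda_0+\lambda\cdot(y_i-z))=\sum q_j\lambda_0^j$, so that $q_d=1$. The conditions $\delta_k\ge S$ and $\delta_k\le S$ say that $\max_j|q_j|e^{-jS}$ is attained for some $j\ge k$, respectively for some $j<k$.

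On $W_1$ put $\Phi=\sum_{i\le k}U(y_i)$ and $\psi=-\sum_{i>k}\delta_i$. By Lemma \ref{lem:norm}, $\Phi=\log|g|$ and $\psi=\max_j\log|g_j|$ with $g,g_j\in\CO(W_1)$. Here the $g_j$ are the coefficients of $\prod_{i>k}\lambda\cdot(y_i-z)$. We have $-d\delta_{k+1}\le\psi\le-\delta_{k+1}$.

Let $\Psi=\Phi+2\mu\psi/S$. On $E_T\cap W_1$, the points $y_1,\dots,y_k$ lie in $E_t$, so $\Psi\le0$. On $\widehat{E_T}\cap W_1$ we have $U(y_i)\le\mu$ for $i\le k$. If moreover $\delta_k\le S$, then $\Psi\le(k-c_{k-1})\mu$ by $\mathbf S_{k-1}$. If instead $\delta_{k+1}\ge S/2$, then $\Psi\le(k-1)\mu$. Approximate $2\mu/S$ by rational numbers, and apply Lemma \ref{lem:rossi} to products of powers of $g$ and $g_j$. We obtain
\[
\Psi\le(k-c_{k-1})\mu\qquad\text{on }\widehat{E_T}\cap W_1 .
\]

\textbf{Step 2.} Let $z\in\Omega^N$ represent a point of $\widehat{E_T}$ with $\delta_{k+1}(z)\le\sigma_{k+1}T$. If $\delta_k(z)\le S$, then $\mathbf S_{k-1}$ applies. So assume that $\delta_k(z)>S$.

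Let $z'=z+(v,0)\in\widehat{E_T}$, where $v$ represents the Gauss point over $\Omega$ of the polydisc of radius $e^{-T}$ in $\A^n$. By Lemma \ref{lem:norm}, the numbers $\min\{\delta_i,T/d\}$ are the same for $z$ and $z'$. Thus $z'\in W_1$, and Step 1 gives
\[
\Phi(z')\le(k-c_{k-1})\mu+2\mu d\sigma_{k+1}/\sigma_k=(k-c_{k-1}/2)\mu .
\]
So one of the points $y=y_i(z')$ with $i\le k$ has $U(y)-\mu\le-c_{k-1}\mu/(2k)$. It lies within $e^{-S}$ of $x=y_1(z)$. Apply Proposition \ref{prop:harnack} to $U-\mu$, with $S/a$ in place of $t$ and with $\Lambda=a/\sigma_k$. We get $U(x)-\mu\le-c_{k-1}\mu/(2kH)$. This is $\mathbf S_k$, with $c_k=c_{k-1}/(2kH)$. \qed

\section{Convergence of envelopes}\label{sec:conv}

\begin{proof}[Proof of Theorem A]
In the first two steps we prove (2) in the setting of \S\ref{ss:cones}. Let $f$ have level $t$, and let $F$ be a form of degree $k$ with $\|F\|_f\le1$. The function $\env_m(f)$ is continuous and $X(K)$ is dense. So it suffices to prove that
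\[
\env_m(f)(x)\ge v-Ctm^{-\alpha},\qquad v=\tfrac1k\log|F(x)|,
\]
for $x\in Y(K)$ with $|x|=1$ and $F(x)\ne0$.

\smallskip
\textbf{Step 1.} Suppose that $X$ is smooth. For $z\in Y(K)$ we have $|F(z)|^{1/k}\le|z|e^{f(z)}$. If $|y|=1$, then either $f(z)=f(y)$ or $|z|<e^t|z\wedge y|$. Hence \eqref{eq:tube} holds with $Y'=Y$ and $T=3t$. Corollary \ref{cor:roots} gives
\[
\env_m(f)(x)\ge v-\big(Ct-2\log|\Delta(x)|\big)/m.
\]
There are finitely many adapted coordinate systems whose forms $\Delta$ have no common zero on $X$. Passing from one to another changes the metric by a fixed PL function, and levels by a bounded amount. This gives the estimate with $\alpha=1$.

\smallskip
\textbf{Step 2.} Suppose that $X$ is unibranch, and fix adapted coordinates. Let
\[
E=\{y\in Y^\an:\ \log|y|\le-2t-f(y)\},
\]
including the vertex. This set lies in $\D$ and contains the ball of radius $e^{-3t}$ in $Y^\an$. Since $f$ has level $t$, we have $E_{4t}\cap Y^\an=E$. The function $\frac1k\log|F|+2t$ is at most $0$ on $E$, and at most $3t$ on $\D\cap Y^\an$. For $T\ge4t$, Theorem \ref{thm:hull} bounds it on $\widehat{E_T}\cap Y^\an$ by $\eta=3Ct(4t/T)^\beta$.

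Choose $c\in K$ with $v+\log|c|+2t=2\eta$. Then $cx\notin\widehat{E_T}$. So there is a polynomial $G$ with $|G(cx)|>1=\sup_{E_T}|G|$. The set $E_T$ is stable under multiplication by units, so we may take $G$ homogeneous, say of degree $k'$.

Let $y\in Y(K)$ have norm one. Every $z\in K^N$ with $|z|\le1$ can be written as $\lambda y+w$, with $|\lambda|\le1$ and $|w|=|z\wedge y|$. This point lies in $E_T$ if $|\lambda|\le e^{-2t-f(y)}$ and $|w|\le e^{-T}$. By homogeneity,
\[
|G(z)|^{1/k'}\le\max\{e^{2t+f(y)},e^T|z\wedge y|\}.
\]
After scaling by $e^{-2tk'}$, the form $G$ therefore satisfies \eqref{eq:tube} with $Y'=\A^N$. Corollary \ref{cor:roots} gives
\[
\env_m(f)(x)\ge-\log|c|-2t-CT/m=v-2\eta-CT/m .
\]
Taking $T=4tm^{1/(1+\beta)}$, we obtain the estimate with $\alpha=\beta/(1+\beta)$.

\smallskip
\textbf{Step 3.} In general, take $K'/K$ complete and algebraically closed with $|K'^\times|=\R_{>0}$. Then $X'=(X_{K'})_{\rm red}$ is a disjoint union of irreducible unibranch varieties, which are smooth if $X$ is. Embed each of them by a multiple of $L$. The metric differs from the standard one by a PL function. So (2) holds on $X'$ for all large $m$ divisible by a fixed integer. Lemma \ref{lem:descent} gives (1) and (2) on $X$, again for $m$ divisible by a fixed integer $r$.

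Finally, let $jL$ be globally generated for $j\ge j_0$. For $j_0\le j<j_0+r$ we have $\env_{\theta,j}(f)\ge-t-C$, while $\env_\theta(f)\le t$. By superadditivity, the estimates extend to all large $m$, with an additional error $Ct/m$.
\end{proof}

\section{Envelope conjecture}\label{sec:conj}

Outside the ample cone, envelopes may take the value $-\infty$. The following statement replaces uniform convergence.

\begin{prop}\label{prop:key}
Let $X$ be an irreducible unibranch projective variety over any complete non-archimedean field. Let $\omega$ be a positive form, and let $\theta\in\CZ(X)$ with $\FS(\theta)\ne\emptyset$. Put $V=\env_\theta(0)$. For every rational $\eps>0$ there is $w\in\FS(\theta+\eps\omega)$ with $V\le w\le\eps$.
\end{prop}
\begin{proof}
Replace $\theta$ and $\omega$ by multiples. We may then assume that their bundles $L$ and $A$ are line bundles, that $\omega$ is defined by sections of $A$, and that $H=L+A$ is ample. Fix a bounded $\chi\in\FS(\theta+\omega)$ with $\chi\ge0$. If $w\in\FS(\theta+\eps\omega)$ and $w\ge(1+\eps)V-c$, then
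\begin{equation}\label{eq:rescale}
V\le\frac{w+c+\eps\chi}{1+\eps}\in\FS(\theta+2\eps\omega).
\end{equation}
So it is enough to find, for arbitrarily small $\eps$,
\begin{equation}\label{eq:goal}
w\in\FS(\theta+\eps\omega)\quad\text{with}\quad(1+\eps)V-\eps\le w\le0 .
\end{equation}

In Steps 1 and 2 we assume that $X$ is geometrically unibranch. By Lemma \ref{lem:descent}(2), applied with $m$ large and divisible, \eqref{eq:goal} descends from $K'$ to $K$. Thus we may assume that $K$ is algebraically closed with $|K^\times|=\R_{>0}$, and work on one component. There are then nonzero sections $s_1,\dots,s_r$ of $A$ with $\max|s_i|=1$. Let $s$ denote any one of them, and let $\eps<1/4$.

\smallskip
\textbf{Step 1.} We show that $V$ is bounded above by some element of $\FS(\theta+4\eps\omega)$.

Put $f_M=\max\{\log|s|,-M\}$. Then $V+\log|s|\le\env_{\theta+\omega}(f_M)$. By Theorem A(2) and \S\ref{ss:level}, for every sufficiently large $m$ we have
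\begin{equation}\label{eq:allM}
V+\log|s|\le\env_{\theta+\omega,m}(f_M)+\tfrac12\eps^2M\qquad\text{for all }M\ge1 .
\end{equation}
Let $\nu\colon X^\nu\to X$ be the normalization. Fix such an $m$ for which $\eps m$ is an integer and $s^{\eps m}$ kills the $s$-power torsion of $\nu_*\CO_{X^\nu}/\CO_X$. Put $j=(1-\eps)m$. Let $\mathcal E\subset H^0(X,mH)$ be the space of sections which are divisible by $s^j$ on $X^\nu$. Its elements are divisible by $s^{(1-2\eps)m}$ on $X$.

The space $\mathcal E$ is cut out by finitely many linear forms of the following kind. Take an analytic disc in $X^\nu$ transverse to a component of $\operatorname{div}(s)$ at a general point, and let $b$ be the order of $s$ on it. The linear form is a Taylor coefficient of order less than $jb$ on this disc. Suppose that $\|\sigma\|_{f_M}\le1$. Cauchy's inequality on the subdisc where $|s|\le e^{-M}$ bounds each of these forms at $\sigma$ by $Ce^{-(m-j)M}$. Hence
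\[
\sigma=s^{(1-2\eps)m}\tau+\sigma',\qquad|\tau|\le C,\qquad|\sigma'|\le Ce^{-\eps mM},
\]
where $\tau\in H^0(X,m(L+2\eps A))$ and $C$ is independent of $M$ and $\sigma$.

Let $x$ satisfy $|s|(x)=1$ and $V(x)>-\infty$. Take $M=M_0-2V(x)/\eps$, where $M_0$ is a large constant. By \eqref{eq:allM} we can choose $\sigma$ as above with
\[
\tfrac1m\log|\sigma|(x)\ge V(x)-\eps^2M\ge-\tfrac34\eps M.
\]
For $M_0$ large, independently of $x$, this forces $|\tau|(x)=|\sigma|(x)$. Letting $s$ vary, we get
\[
\env_{\theta+2\eps\omega,m}(0)\ge(1+2\eps)V-C\qquad\text{on }X^\an.
\]
The assertion now follows from \eqref{eq:rescale}.

\smallskip
\textbf{Step 2.} By Step 1 for $\eps/4$, there is $w_0=\frac1{m_0}\log\max|\tau_j|\in\FS(\theta+\eps\omega)$ with $V\le w_0$. We may assume that $m_0H$ is very ample and $\eps m_0$ is an integer. Put $g_j=s^{(1-\eps)m_0}\tau_j\in H^0(X,m_0H)$. Let $(h_i)$ be a basis of this space with $\max|h_i|\ge1$. Choose $C_1\ge0$ such that all $|\tau_j|$ and $|h_i|$ are at most $e^{m_0C_1}$. Then choose $M$ with
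\begin{equation}\label{eq:M}
1+C_1-\eps M<-(1+C_1)/\eps-\eps .
\end{equation}
The function
\[
f=\max\Big\{-M,\ \min\big\{\log|s|,\ \tfrac1{m_0}\log\max|g_j|\big\}\Big\}
\]
has finite level and dominates $V+\log|s|$. By Theorem A there are $m=km_0$ and finitely many $\sigma\in H^0(X,mH)$ such that $\|\sigma\|_f\le1$ and
\[
\max_\sigma\tfrac1m\log|\sigma|\ge V+\log|s|-\eps .
\]

Let $|\rho|=e^{-m_0M}$. The sections $g_j,\rho h_i$ embed $X$ in a projective space, and $|\sigma|\le\max\{|g_j|,|\rho h_i|\}^k$. Apply the spectral radius formula on the unit ball of the cone over this embedding. It shows that, for $l$ large and divisible, $\sigma^l$ is a form of degree $kl$ in the $g_j$ and $\rho h_i$, with coefficients bounded by $e^{ml}$. Write $\sigma^l=\sigma'+\sigma''$, where $\sigma'$ collects the monomials of degree at least $(1-\eps)kl$ in the $g_j$. Since $(1-\eps)^2\ge1-2\eps$, we have $\sigma'=s^{(1-3\eps)ml}\tau$ with $\tau\in H^0(X,ml(L+3\eps A))$, and
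\[
\tfrac1{ml}\log|\tau|\le1+C_1+\eps\log|s|,\qquad\tfrac1{ml}\log|\sigma''|\le1+C_1-\eps M .
\]

We claim that $|\tau|\le1$. Where $\log|s|\le-(1+C_1)/\eps$, this follows from the first inequality. Elsewhere, \eqref{eq:M} shows that $|\sigma|^l$ and $|\sigma''|$ are both at most $|s|^{ml}$, and the claim follows again.

Let $x$ satisfy $|s|(x)=1$ and $V(x)\ge-C_1/\eps$. For the $\sigma$ which is largest at $x$, \eqref{eq:M} gives $|\sigma''|(x)<|\sigma|^l(x)$. Hence $\frac1{ml}\log|\tau|(x)\ge V(x)-\eps$. On the set $\{V\le-C_1/\eps\}$ we have instead $w_0-C_1\ge(1+\eps)V$. Therefore the maximum of $w_0-C_1$ and of the functions $\frac1{ml}\log|\tau|$, for all $s$ and $\sigma$, satisfies \eqref{eq:goal} with $3\eps$ in place of $\eps$.

\smallskip
\textbf{Step 3.} Now let $X$ be only unibranch, of positive dimension. The set $\Sigma$ where $X$ is not geometrically unibranch is constructible. We claim that it is finite. By Poonen's theorem \cite{Poo01}, a morphism of $K$-schemes of finite type whose image has positive dimension sends some closed point to a point with the same residue field. If $\Sigma$ were infinite, some point of $X^\nu$ above $\Sigma$ would therefore have trivial residue extension. It is the only point of its fibre, which contradicts the definition of $\Sigma$.

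Let $X_1\to X$ be the normalization of $X$ in $X\smallsetminus\Sigma$. It is finite, bijective and an isomorphism outside $\Sigma$, so $X_1^\an=X^\an$. Relative normalization commutes with \'etale base change. So the punctured strict henselizations of $X_1$ above $\Sigma$ are connected. They are also unibranch, hence irreducible. Thus $X_1$ is geometrically unibranch, and \eqref{eq:goal} holds on $X_1$.

Let $v=\frac1m(\log|\sigma|+c)\le0$ be one term of the resulting function. It remains to find $w\in\FS(\theta+2\eps\omega)$ on $X$ with $(1+\eps)v-\eps\le w\le0$. Let $\mathfrak c$ be the conductor of $X_1\to X$, and let $Z\subset X_1$ be the finite scheme it defines. Fix $k$ such that $\mathfrak c\otimes kA$ is generated by sections $b_i$ and $H^0(X_1,kA)\to H^0(Z,kA)$ is onto. Trivialize the bundles on $X$ near $\Sigma$.

Let $x\in\Sigma$ with $\sigma(x)\ne0$. Using a linear splitting, choose $h_l\in H^0(X_1,kA)$ equal to $\sigma^{-l}$ on the component of $Z$ at $x$, and to $0$ on the others. Then $h_l\sigma^l$ is a section on $X$. The spectral radius formula in the finite local algebra $\CO_{Z,x}$ gives $\sup|h_l|\le e^{o(l)}|h_l|(x)$. For $l$ large, the function $v+\frac1{ml}\log(|h_l|/\sup|h_l|)$ is thus at least $v-\eps$ near $x$.

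Put $\phi=\log\max|b_i|-\sup\log\max|b_i|$. Outside the neighbourhoods just obtained we have $\phi\ge C(v-1)$, since a power of $\sigma$ lies in $\mathfrak c$ at the remaining points of $\Sigma$. So $v+\phi/(ml)\ge(1+\eps)v-\eps$ there, for $l$ large. All these functions are nonpositive and belong to $\FS(\theta+2\eps\omega)$ on $X$. We take their maximum.
\end{proof}

\begin{proof}[Proof of Theorem B]
Suppose that $X$ is unibranch. Its components are disjoint, so we may assume that it is irreducible. Let $\theta=\sum a_\nu\omega_\nu$ and $\omega=\sum\omega_\nu$. Write $\theta'\succ\theta$ if $\theta'=\sum a'_\nu\omega_\nu$ with rational $a_\nu'>a_\nu$. Let $u=(\sup u_i)^\star$, where the $u_i$ are $\theta$-psh and uniformly bounded above.

Call a Fubini--Study function $w$ \emph{admissible} if $w\ge\env_{\theta'}(f)$ for some $\theta'\succ\theta$ and some PL function $f>u$. Dini's lemma gives $u_i\le\env_{\theta'}(f)$. Since $w$ is usc, it follows that $w\ge u$.

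Given such $\theta'$ and $f$, choose $\eps$ with $\theta'-\eps\omega\succ\theta$ and $f-\eps>u$. Proposition \ref{prop:key} gives $w\in\FS(\theta')$ with
\[
\env_{\theta'-\eps\omega}(f-\eps)\le w\le f.
\]
So $w$ is admissible and $w\le\env_{\theta'}(f)$. It follows that the pairs $(\theta',w)$, with $\theta'\succ\theta$ and $w\in\FS(\theta')$ admissible, form a net which decreases in both entries. Its limit is $(\theta,u)$, so $u$ is $\theta$-psh.

Conversely, suppose that $X$ is not unibranch. Then some closed point $x$ has two preimages $x_1,x_2$ in $X^\nu$. Let $\omega$ be a positive form on an ample line bundle $A$. For large $m$, choose $\sigma\in H^0(X^\nu,mA)$ with $\sigma(x_1)\ne0=\sigma(x_2)$, and choose $c\in H^0(X,mA)$ in the conductor. We take both to be nonzero on every component. Put $\psi=\frac1m\log|\sigma|$. The functions $\psi+\frac1{ml}\log(|c|/\sup|c|)$ belong to $\FS(2\omega)$ on $X$. Their regularized supremum $u$ equals $\psi$ where $c\ne0$, so $u(x)\ge\psi(x_1)>-\infty$.

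Suppose that $u$ is $2\omega$-psh, and let $f\ge\psi$ be a PL function on $X^\nu$. By \eqref{eq:cover}, the supremum of $u\circ\nu-f$ is attained on a finite union of Shilov boundaries. The section $c$ does not vanish there, so $u\circ\nu\le f$. Hence $u(x)\le\psi(x_2)=-\infty$, a contradiction.
\end{proof}

\section{Optimality of the rates}\label{sec:sharp}

For Theorem C(1), take the standard metric on $\CO_{\PP^1}(1)$ and
\[
f=\max\{0,\tfrac12\log|z|+1,\log|z|\}-\log^+|z|.
\]
Then $\env(f)=f$. If $g=\sum_{j\le m}a_jz^j$ has $\|g\|_f\le1$, then $\log|a_j|\le2\min\{j,m-j\}$. For odd $m$, we thus have $\env_m(f)\le1-1/m$ at the Gauss point, where $f=1$.

The rest of the section proves Theorem C(2). Let $p=\operatorname{char}K$.

\subsection{A surface singularity}
Let $J\ge1$ be an integer such that $M=J+3$ is prime to $p$. Let $F_1,F_2,F_3$ be binary forms of degree $M$ over a finite field $\mathbb F_{q_0}\subset K$, with squarefree product. Define $S\subset\A^5$ by
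\[
w_1^M=F_1(x,y),\qquad w_2^M=F_2(x,y+x^2),\qquad w_3^M=F_3(x+y^2,y).
\]
The projection $\pi=(x,y)$ is finite and flat of degree $M^3$, and $0$ is the only point above the origin. The tangent cone at $0$ is the cone over a smooth complete intersection curve. So $S$ is normal at $0$, and integral. We have $|z|=|\pi(z)|$ when $|\pi(z)|<1$.

\begin{lemma}\label{lem:g}
For $(z,z')\in(S\times S)^\an$, put $s=-\log|z'|$ and $\delta=-\log|z-z'|$. On $\{\delta>s>0\}$ there is a function $g$ which is locally of the form $\max_{j\le3}\log|h_j|$, with $h_j$ analytic, and which satisfies
\[
Js-\delta\le g\le(J+1)s-\delta .
\]
\end{lemma}
\begin{proof}
Let $P=0$ be a smooth plane curve of degree $M$ over a finite field. Let $a,a'$ be points of its cone with $|a-a'|<|a'|$. We claim that $\log|a\times a'|-(M-1)\log|a'|$ is locally the logarithm of the absolute value of an analytic function.

Normalize $|a'|=1$, and put $v=a\times a'$ and $\mathbf n=\nabla P(a')$. Then $|\mathbf n|=1$ and $\mathbf n\cdot a'=0$. Taylor's formula gives $|\mathbf n\cdot a|\le|v|^2$, so $|v\times\mathbf n|\le|v|^2$. It follows that $|v_i|=|v||\mathbf n_i|$ whenever $|\mathbf n_i|>|v|$. These open conditions cover the domain. On the $i$-th of them the function equals $\log|v_i/\partial_iP(a')|$, which proves the claim.

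The maps $\phi_1=(x,y,w_1)$, $\phi_2=(x,y+x^2,w_2)$ and $\phi_3=(x+y^2,y,w_3)$ send $S$ to such cones. They preserve norms on $\{|z|<1\}$. Put
\[
D=\max_j|\phi_j(z)\times\phi_j(z')|/|z'|^2,\qquad g=\log D+Js.
\]
By the claim, $g$ has the required local form. Clearly $D\le|z-z'|/|z'|$. For the lower bound, assume by symmetry that $|x'|=|z'|$. Each of $y/x$, $y/x+x$ and $w_j/x$ changes by at most $D$ between $z$ and $z'$ for $j=1,2$. Hence so do $x$, $y$, $w_1$ and $w_2$. The same holds for $w_3/(x+y^2)$, and hence for $w_3$. Thus $|z-z'|\le D$.
\end{proof}

\subsection{Construction of psh functions}
Fix integers $\lambda\ge2$ and $n\ge1$, and put $\Lambda=2^\lambda$. Take $J\ge8\Lambda+4$ as above, and let $\Gamma\ge2J$ be a power of $2$. Consider $S\times S\times\A^{n+1}$, with coordinates $(z,\xi,\zeta_0,\dots,\zeta_n)$, and write $\zeta=\zeta_0$. Let $X$ be the normalization of its closure in $\PP^{n+11}$, and let $\theta$ be the pullback of the standard metric on $\CO(1)$. The normalization is an isomorphism over the affine region $\{|z|,|\xi|<1\}$.

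Let $k\ge1$. Put
\[
s_i=\Lambda^i,\quad T=s_k,\quad r=\lambda k+1,\quad N_l=\Gamma^{r-l}\ \ (0\le l<r),\quad N_r=0 .
\]
Let $q$ be a power of $q_0$ with $2T\le q\le2q_0T$. Let $R\ge4$ be the least power of $2$ with $R^n\ge5qN_0$. As $k\to\infty$,
\begin{equation}\label{eq:R}
R=O\big(T^{(1+\log_2\Gamma)/n}\big).
\end{equation}

Define $\gamma(\zeta)=\sum_{l=0}^rc_l\zeta^{N_l}\mathbf e_l$. Here $|c_l|=e^{-2^l/q}$, and $\mathbf e_l$ is $(1,0)$ or $(0,1)$ according to the parity of $l$. Put
\[
\tau=-\log|\zeta|,\qquad s=\min_l\,(2^l+qN_l\tau).
\]
The numbers $2^l/(N_l-N_{l+1})$ increase strictly. So the minimum is attained by one index or by two consecutive ones. Hence $|\gamma(\zeta)|=e^{-s/q}\ge e^{-1}$.

Let $\tilde\gamma$ be obtained from $\gamma$ by replacing each $\zeta^{N_l}$, $l<r$, with $\zeta_j^{N_l/R^j}$, where $R^j\le N_l<R^{j+1}$. Let $\Phi$ be the vector with components
\[
\zeta_{j+1}-\zeta_j^R\ \ (0\le j<n),\qquad\zeta_n,\qquad\pi(\xi)-\tilde\gamma,
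\]
together with the fourth powers of the coordinates of $z$. These are polynomials over $K^\circ$ of degree at most $R$.

On $\mathcal W=\{|\Phi|<e^{-1}\}$, all coordinates have absolute value less than $1$, and $|\xi|=|\gamma(\zeta)|$. Let $z'=\xi^q\in S$ be the image of $\xi$ under Frobenius. Then $-\log|z'|=s\in(1,2T]$, in agreement with the notation of Lemma \ref{lem:g}. Define the following functions on closed subsets of $\mathcal W$:
\begin{align*}
A_i&=8^{-i}s_i^{-1}\big(g-qN_{\lambda i-1}\tau\big)&&\text{on }\{\delta\ge2s,\ s\le2s_i\},&&1\le i\le k,\\
B_i&=8^{-i}s_i^{-1}\big((J-2)s_i-\delta\big)&&\text{on }\{s\ge s_i\},&&0\le i\le k .
\end{align*}
Locally, each is a maximum of positive rational combinations of functions $\log|h|$, plus a constant. We have $A_i\le2J8^{-i}$ and $B_i\le J8^{-i}$.

\begin{lemma}\label{lem:glue}
At each boundary point in $\mathcal W$ of its domain, each of these functions is either negative, or strictly smaller than another one which is defined near that point.
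\end{lemma}
\begin{proof}
The function $B_0$ is defined everywhere, so let $i\ge1$ and $l=\lambda i$.

Suppose that $\delta\le2s$ and $s\le2s_i$. Let $j<i$ be maximal with $s>s_j$. Then $s\le2\Lambda s_j$, so $B_j\ge8^{-j}(J-2-4\Lambda)\ge4J8^{-i}$. This settles the points with $\delta=2s$ for $A_i$, and the points with $s=s_i$, $\delta\le2s$ for $B_i$.

If $s=2s_i$, then $qN_l\tau\ge s_i$, so $qN_{l-1}\tau\ge\Gamma s_i$. Since $g\le2(J-1)s_i$, we get $A_i<0$.

Finally, suppose that $s=s_i$ and $2s<\delta<\infty$. The minimum defining $s$ is attained at an index less than $l$, so $qN_{l-1}\tau\le s_i$. Thus $A_i\ge8^{-i}s_i^{-1}((J-1)s_i-\delta)>B_i$. If $\delta=\infty$, then $B_i=-\infty$.
\end{proof}

Let $\ell$ be $\log^+$ of the norm of the affine coordinates, and put
\[
u_k=\max\Big\{\ell,\ \frac{\log|\Phi|+3}R,\ \frac{A_i}{2JR},\ \frac{B_i}{2JR}\Big\}-\ell,
\]
each term being used on its domain. The second term dominates the $A_i$ and $B_i$ terms where $|\Phi|>e^{-2}$. By Lemma \ref{lem:glue}, $u_k$ extends to a PL function on $X^\an$ whose metric is semipositive at every point. Semipositivity of PL metrics is local \cite[\S3]{GM19}, and semipositive model metrics on ample bundles are uniform limits of Fubini--Study metrics \cite[\S7]{BE21}. So $u_k$ is a uniform limit of elements of $\FS(\theta)$. Also $0\le u_k\le3/R$.

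\subsection{Proof of Theorem C(2)}
Define
\[
f_k=\min\Big\{1,\ \max\big\{0,\ \log|\Phi|+4,\ -\log|\zeta^{R^n}|-4,\ \log|z-\xi^q|+2J+3\big\}\Big\},
\]
and extend it by $1$ at infinity. This function is the pullback of a function of level $2J+4$ on $\PP^{n+11}$. So its level is bounded independently of $k$. Where $f_k<1$, we have $|\Phi|<e^{-3}$, $s<2$ and $\delta>2J+2$, and hence $u_k=0$. Thus $u_k\le3f_k/R$ everywhere.

Consider the affinoid curve
\[
\mathcal C_k:\qquad|\zeta^{R^n}|\le e^{-4},\quad\zeta_j=\zeta^{R^j},\quad\pi(\xi)=\gamma(\zeta),\quad z=\xi^q .
\]
It is finite over a disc, and $f_k=0$ on its Shilov boundary. Let $x_k\in\mathcal C_k$ be a point with $\zeta=0$. Its $z$-coordinate has norm $e^{-2T}$. Let $y_k$ be obtained from $x_k$ by setting $z=0$. At $y_k$ we have $s=\delta=2T$, so the term $B_k$ gives
\[
u_k(y_k)\ge8^{-k}(J-4)/(2JR).
\]

Now write $R=R_k$. Translate the $k$-th construction in the variable $\zeta_n$ by $a_k$, where the $a_k\in\overline{\mathbb F}_p$ are distinct. Put
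\[
u=\sum_{k\ge1}2^{-k}u_k,\qquad f=\sum_{k\ge1}2^{-k}\frac{3f_k}{R_k},\qquad b_k=\sum_{k'\ne k}2^{-k'}\frac3{R_{k'}} .
\]
Then $f$ is continuous and of finite level, $0\le f\le1$, and $u\le\env_\theta(f)$. For $k'\ne k$, we have $u_{k'}=3/R_{k'}$ and $f_{k'}=1$ on $\mathcal C_k$ and at $y_k$. Hence
\[
\env_\theta(f)(y_k)\ge b_k+16^{-k}(J-4)/(2JR_k).
\]

Let $m=\lfloor T/M^3\rfloor$, and let $h$ be a section of degree $m$ with $\|h\|_f\le1$. We view $h$ as a function on the affine part. By the maximum principle on $\mathcal C_k$, we have $|h(x_k)|\le e^{mb_k}$. Fix all the variables except $z$, and consider $h-h(y_k)$ on $\{z\in S^\an:|z|\le e^{-1}\}$. It is bounded by $e^m$, and the non-leading coefficients of its characteristic polynomial over the bidisc vanish at the origin. The Schwarz lemma gives
\[
|h(x_k)-h(y_k)|\le e^{m-(2T-1)/M^3}\le1.
\]
Therefore $\env_{\theta,m}(f)(y_k)\le b_k$.

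Since $16^{-k}=T^{-4/\lambda}$, it follows from \eqref{eq:R} that, for some $c>0$ and infinitely many $m$,
\[
\sup\big(\env_\theta(f)-\env_{\theta,m}(f)\big)\ge c\,m^{-4/\lambda-(1+\log_2\Gamma)/n}.
\]
Given $\alpha$, choose $\lambda>8/\alpha$, then $J$ and $\Gamma$, and finally $n>2(1+\log_2\Gamma)/\alpha$. \qed

\begin{thebibliography}{GJKM19}
\bibitem[BE21]{BE21} S. Boucksom and D. Eriksson, \emph{Spaces of norms, determinant of cohomology and Fekete points in non-Archimedean geometry}, Adv. Math. 378 (2021).
\bibitem[Ber90]{Ber90} V. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.
\bibitem[BFJ16]{BFJ16} S. Boucksom, C. Favre and M. Jonsson, \emph{Singular semipositive metrics in non-Archimedean geometry}, J. Algebraic Geom. 25 (2016).
\bibitem[Bha20]{Bha20} B. Bhatt, \emph{Cohen--Macaulayness of absolute integral closures}, arXiv:2008.08070.
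\bibitem[BJ22]{BJ22} S. Boucksom and M. Jonsson, \emph{Global pluripotential theory over a trivially valued field}, Ann. Fac. Sci. Toulouse Math. 31 (2022).
\bibitem[ELS03]{ELS03} L. Ein, R. Lazarsfeld and K. Smith, \emph{Uniform approximation of Abhyankar valuation ideals in smooth function fields}, Amer. J. Math. 125 (2003).
\bibitem[FGK25]{FGK25} Y. Fang, W. Gubler and K. K\"unnemann, \emph{On the non-archimedean Monge--Amp\`ere equation in mixed characteristic}, arXiv:2203.12282.
\bibitem[FHX26]{FHX26} Y. Fang, J. Han and M. Xia, \emph{The envelope property for unibranch projective varieties}, arXiv:2611.26301.
\bibitem[FN80]{FN80} J. E. Forn\ae ss and R. Narasimhan, \emph{The Levi problem on complex spaces with singularities}, Math. Ann. 248 (1980).
\bibitem[GJKM19]{GJKM19} W. Gubler, P. Jell, K. K\"unnemann and F. Martin, \emph{Continuity of plurisubharmonic envelopes in non-archimedean geometry and test ideals}, Ann. Inst. Fourier 69 (2019).
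\bibitem[GM19]{GM19} W. Gubler and F. Martin, \emph{On Zhang's semipositive metrics}, Doc. Math. 24 (2019).
\bibitem[Hei97]{Hei97} R. Heitmann, \emph{The plus closure in mixed characteristic}, J. Algebra 193 (1997).
\bibitem[HH92]{HH92} M. Hochster and C. Huneke, \emph{Infinite integral extensions and big Cohen--Macaulay algebras}, Ann. of Math. 135 (1992).
\bibitem[HH95]{HH95} M. Hochster and C. Huneke, \emph{Applications of the existence of big Cohen--Macaulay algebras}, Adv. Math. 113 (1995).
\bibitem[HH02]{HH02} M. Hochster and C. Huneke, \emph{Comparison of symbolic and ordinary powers of ideals}, Invent. Math. 147 (2002).
\bibitem[Izu85]{Izu85} S. Izumi, \emph{A measure of integrity for local analytic algebras}, Publ. Res. Inst. Math. Sci. 21 (1985).
\bibitem[MS18]{MS18} L. Ma and K. Schwede, \emph{Perfectoid multiplier/test ideals in regular rings and bounds on symbolic powers}, Invent. Math. 214 (2018).
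\bibitem[Poi13]{Poi13} J. Poineau, \emph{Les espaces de Berkovich sont ang\'eliques}, Bull. Soc. Math. France 141 (2013).
\bibitem[Poo01]{Poo01} B. Poonen, \emph{Points having the same residue field as their image under a morphism}, J. Algebra 243 (2001).
\bibitem[Rob56]{Rob56} A. Robinson, \emph{Complete theories}, North-Holland, 1956.
\bibitem[Ros06]{Ros06} J.-P. Rosay, \emph{Polynomial convexity and Rossi's local maximum principle}, Michigan Math. J. 54 (2006).
\bibitem[RS24]{RS24} S. Rodr\'iguez-Villalobos and K. Schwede, \emph{The Brian\c con--Skoda theorem via weak functoriality of big Cohen--Macaulay algebras}, arXiv:2406.02433.
\bibitem[Wu26]{Wu26} L. Wu, \emph{On the local theory of non-archimedean psh functions}, arXiv:2609.27610.
\end{thebibliography}

\end{document}
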